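\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\hZ}{\widehat{\Z}}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\sB}{\mathsf B}
\newcommand{\hB}{\widehat{\mathsf B}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathbf f}
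\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hopf}{\operatorname{Hopf}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Quantum groups at roots of unity of the same order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the module category of a quantum group at a root of unity
depends on the root only through its order. Let $\zeta$ and $\zeta'$ be
roots of unity of the same order in $\C$ or in a field of positive
characteristic. For Lusztig's quantum group of any finite type, we show
that the categories of finite-dimensional modules at $\zeta$ and $\zeta'$
are isomorphic by a linear functor which preserves weight spaces. Hence the
characters of simple and tilting modules depend only on the order and on
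the characteristic. We then prove the corresponding isomorphism of algebras
for the small quantum groups attached to finite-dimensional Nichols
algebras of diagonal type, including those of super type. There is no
restriction on the order or on the characteristic. Both results come from
twisting connected braided Hopf algebras by the profinite
Grothendieck--Teichm\"uller group.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lu}, Lusztig attached to every root datum a quantum group with
divided powers over $\Z[v,v^{-1}]$. Sending $v$ to a root of unity $\zeta$
in a field $\kk$, one obtains a module category which is usually not
semisimple, together with a finite-dimensional small quantum group. The
defining relations of these algebras involve $\zeta$ itself, whereas the
linkage principle and the known character formulas involve only its order.
This raises the question whether two roots of unity of the same order
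always give equivalent categories. For $\kk=\C$, a field automorphism
carries one root to the other. Numerical invariants therefore agree, but
the resulting equivalence is not $\C$-linear. In characteristic $p$, field
automorphisms reach only the powers $\zeta^{p^k}$, and even the equality of
the dimensions of the simple modules is in question.

In type $A$ the answer is known. Brundan--Kleshchev \cite{BK} and Rouquier
\cite{Ro1} identified Hecke algebras of type $A$ with quiver Hecke
algebras, whose relations do not mention $\zeta$. This proved the conjecture
of Mathas that their decomposition numbers depend only on the order of
$\zeta$ and the characteristic. The method was extended to $q$-Schur
algebras in \cite{SW}. In the other types, the results that we know concern
characteristic zero or sufficiently large characteristic. For odd orders
larger than the Coxeter number, Andersen, Jantzen and Soergel \cite{AJS}
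obtained the principal block of the small quantum group from a ring which
is independent of $\zeta$. Over $\C$ one may also combine the
Kazhdan--Lusztig equivalence \cite{KL}, at the levels where it is known,
with Fiebig's theorem \cite{Fi} on blocks of Kac--Moody algebras. For small
quantum groups of super and modular type, Vay \cite{Va} has established the
linkage principle, but we know of no independence theorem.

\medskip
Here we answer the question affirmatively in all finite types, for all
orders and in all characteristics. Let $R$ be a complete noetherian local
ring with finite residue field, and let $z,z'$ be units generating the same
closed subgroup of $R^\times$. We prove that the generalized $q$-Schur
algebras over $R$ at $z$ and at $z'$ are isomorphic, by an isomorphism which
fixes the weight idempotents (Theorem~\ref{th:Lusztig}). It follows that,
over $\C$ or any field of positive characteristic, the finite-dimensional
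modules of Lusztig's quantum group at two roots of unity of the same order
form isomorphic categories (Corollary~\ref{cor:field}). We also prove that
the small quantum group of a finite-dimensional Nichols algebra of diagonal
type does not change, as an algebra, when the braiding is replaced by a
power prime to its order (Theorem~\ref{th:small}). Consequently all these
algebras over $\overline\F_p$ are defined over $\F_p$
(Corollary~\ref{cor:form}).

Drinfeld \cite{Dr} showed that the profinite Grothendieck--Teichm\"uller
group changes the braiding and the associator of a braided category while
leaving the underlying category alone. We transport this operation to
connected braided Hopf algebras (Theorem~\ref{th:twist}) and to their
Yetter--Drinfeld modules (Theorem~\ref{th:mod}). The passage from a change of
associator to a change of Hopf algebra goes back to Etingof and Kazhdan
\cite{EK}, and we use it in the form given by \v Severa \cite{Se} and
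Pulmann--\v Severa \cite{PS}. In those papers the associator is a formal
deformation of the identity, so that certain comparison maps are
automatically invertible. For a profinite associator this argument is not
available. Their invertibility (Lemma~\ref{lem:key}) is the main new step.
We should add that the descriptions of small quantum groups and of graded
bialgebras by perverse sheaves in \cite{BFS,KS} make a Galois symmetry of
this kind plausible. Our proof does not use sheaves.

Our isomorphisms are not explicit, and they do not respect the coproducts.
In characteristic zero we show that the algebras are isomorphic to their
Galois conjugates, but we do not prove that they have forms over $\Q$.

\medskip
Section~\ref{sec:cat} sets up profinite braided categories and their
twists. In Section~\ref{sec:hopf} we twist Hopf algebras and their modules.
Section~\ref{sec:Lusztig} treats quantum groups with divided powers, and
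Section~\ref{sec:small} treats small quantum groups.

\section{Profinite braided categories}\label{sec:cat}

Throughout, $R$ is a complete noetherian local commutative ring with finite
residue field $\F$. The group $R^\times$ is profinite, so $z^\kappa$ is
defined for $z\in R^\times$ and $\kappa\in\hZ$. We write $B_n$ and $P_n$ for
the braid group and the pure braid group. A \emph{lax braided functor} is a
lax monoidal functor whose structure maps commute with the braidings. A
commutative algebra in a braided category is the same thing as a lax braided
functor from the category with one morphism.

\subsection{Grothendieck--Teichm\"uller twists}

\begin{definition}
A braided monoidal category is \emph{profinite} if its sets of morphisms are
profinite spaces, and composition and tensor product are continuous.
\end{definition}

In such a category every group $\Aut(X)$ is profinite. Hence the action of
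$P_n$ on $X_1\otimes\dots\otimes X_n$ extends continuously to the profinite
completion $\widehat P_n$.

An element of the group $\GT$ is a pair $g=(\kappa,f)$. Here
$\kappa=2m+1\in\hZ^\times$, and $f$ lies in the closed commutator subgroup
of the free profinite group on two letters. We need two facts from
\cite[\S4]{Dr} and \cite{Ih}.
\begin{enumerate}[(a)]
\item Let $\cC$ be a profinite braided category with associator $a$ and
braiding $c$, and let $\sigma_1,\sigma_2$ be the standard generators of
$B_3$. Then
\[
a^g=a\circ f(\sigma_1^2,\sigma_2^2),\qquad
c^g_{X,Y}=c_{X,Y}\circ(c_{Y,X}c_{X,Y})^m
\]
define a braided category $\cC^g$ with the same underlying category, tensor
product and unit. Moreover $(\cC^g)^{g^{-1}}=\cC$.
\item Every $\kappa\in\hZ^\times$ occurs. Indeed, there is a homomorphism
$\mathrm{Gal}(\overline\Q/\Q)\to\GT$ whose first component is the cyclotomic
character.
\end{enumerate}
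For each $\kappa$ we fix one such element $g$.

\begin{lemma}\label{lem:lax}
A continuous lax braided functor $F\colon\cC\to\mathcal D$ of profinite
braided categories is also a lax braided functor $\cC^g\to\mathcal D^g$, with
the same structure maps. In particular, a commutative algebra in $\cC$ is a
commutative algebra in $\cC^g$.
\end{lemma}

\begin{proof}
The map $F(X_1)\otimes\dots\otimes F(X_n)\to F(X_1\otimes\dots\otimes X_n)$
intertwines the actions of $P_n$. By continuity it intertwines those of
$\widehat P_n$. Apply this for $n=2$ and $n=3$.
\end{proof}

\subsection{Graded modules}

Let $\Gamma$ be an abelian group with a bicharacter
$q\colon\Gamma\times\Gamma\to R^\times$ and a homomorphism
$\hgt\colon\Gamma\to\Z$, called the \emph{height}. For a $\Gamma$-graded
$R$-module $X$ and $n\in\Z$, let $X_n$ be the sum of the components of
height $n$. We denote by $\cV_q$ the category of those $X$ for which every
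$X_n$ is free of finite rank and $X_n=0$ for $n\ll0$. Its morphisms preserve
degrees, its associator is the usual one, and its braiding is
\[
x\otimes y\longmapsto q(\gamma,\delta)\,y\otimes x
\qquad(x\in X_\gamma,\ y\in Y_\delta).
\]
With the product topology on morphisms, $\cV_q$ is profinite. We put
$\ch X=\sum_\gamma(\operatorname{rank}X_\gamma)e^\gamma$.

\begin{lemma}\label{lem:V}
We have $\cV_q^g=\cV_{q_g}$, where
$q_g(\gamma,\delta)=q(\gamma,\delta)^{m+1}q(\delta,\gamma)^m$. The identity
functor, with the tensor structure given by $q^m$, is a braided equivalence
$\cV_{q_g}\to\cV_{q^\kappa}$.
\end{lemma}

\begin{proof}
Pure braids act on tensor products of homogeneous elements by scalars. Hence
$f$ acts trivially, which gives the first assertion. The second follows from
$q_g(\gamma,\delta)q(\gamma,\delta)^m=q(\delta,\gamma)^m
q(\gamma,\delta)^\kappa$.
\end{proof}

\subsection{The universal commutative algebra}

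Let $\sB$ be the strict braided monoidal category freely generated by a
commutative algebra $\bullet$. Its objects are
$\mathbf n=\bullet^{\otimes n}$ for $n\ge0$. A commutative algebra in a
braided category $\cC$ determines a strong braided monoidal functor
$\sB\to\cC$, uniquely up to unique isomorphism.

By naturality of the braiding, each morphism $\mathbf k\to\mathbf n$ has the
form $\mu\circ\beta$. Here $\beta\in B_k$, and $\mu$ is a tensor product of
iterated multiplications and units. There are finitely many such $\mu$.
Therefore
\[
\hB(\mathbf k,\mathbf n)=\varprojlim_K\ \sB(\mathbf k,\mathbf n)/K
\]
is a profinite set, where $K$ runs over the normal subgroups of finite index
in $B_k$.

\begin{lemma}\label{lem:B}
These sets form a profinite braided category $\hB$. Every lax braided
functor $N$ from $\sB$ to a profinite braided category extends uniquely to a
continuous lax braided functor $\widehat N$ on $\hB$. Monoidal natural
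transformations extend as well.
\end{lemma}

\begin{proof}
For $b\in P_n$ we have $b\circ\mu=\mu\circ\mu^*(b)$, where
$\mu^*\colon P_n\to P_k$ is the cabling homomorphism. Given $K$, choose a
normal subgroup $K'$ of finite index in $B_n$ which lies in every
$(\mu^*)^{-1}(K)$. Then the class of $\psi\circ\varphi$ modulo $K$ depends
only on $\psi K'$ and $\varphi K$. Thus composition extends continuously. So
does the tensor product, because $B_k\times B_{k'}\to B_{k+k'}$ is a
homomorphism.

The action of $B_k$ on $\Hom(N(\mathbf k),N(\mathbf n))$ extends to a
continuous action of $\widehat B_k$. This profinite set is therefore a limit
of finite $B_k$-sets, and the equivariant map defined by $N$ extends to
$\hB(\mathbf k,\mathbf n)$. All required identities hold by density.
\end{proof}

\section{Twists of connected Hopf algebras}\label{sec:hopf}

\subsection{Yetter--Drinfeld modules}\label{ss:YD}

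A Hopf algebra $H$ in $\cV_q$ is \emph{connected} if $H_0=R$ and $H_n=0$ for
$n<0$. Its antipode is then invertible. We write $\Hopf(q)$ for the category
of connected Hopf algebras, and $H_+$ for the augmentation ideal. Let
$\cO(H)$ be the category of left Yetter--Drinfeld modules over $H$ in
$\cV_q$; see \cite{Be}. It is a profinite braided category. Its braiding on
$X\otimes Y$ consists of the coaction on $X$, the braiding of $\cV_q$, and
the action on $Y$.

Assume in the rest of this subsection that $R=\F$. Then $\cO(H)$ is abelian
and its tensor product is exact. Let $F(X)\subset X$ be the space of
coinvariants of the coaction. On coinvariant vectors the braiding is that of
$\cV_q$, so $F\colon\cO(H)\to\cV_q$ is lax braided.

The forgetful functor from $\cO(H)$ to $H$-modules has a right adjoint $L$.
Namely, $L(Y)=H\otimes Y$ with the coaction $\Delta\otimes\id$ and the
adjoint action, and the counit of the adjunction is
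$\varepsilon\otimes\id$. The functor $L$ is exact, $F(L(Y))=Y$, and the
canonical map
\begin{equation}\label{eq:proj}
L(Y)\otimes X\longrightarrow L(Y\otimes X)\qquad(X\in\cO(H))
\end{equation}
is an isomorphism, because it is unitriangular with respect to the height in
$X$.

Regard objects $W$ of $\cV_q$ as trivial $H$-modules. Then
\begin{equation}\label{eq:adj}
\Hom_{\cO(H)}(X,L(W))=\Hom_{\cV_q}(X/H_+X,W).
\end{equation}
The functor $X\mapsto X/H_+X$ is oplax braided, by the formula for the
braiding. Hence its right adjoint $L\colon\cV_q\to\cO(H)$ is lax braided. In
particular $A=L(\F)$ is a commutative algebra in $\cO(H)$. As an algebra it
is $H$.

\subsection{Nerves}

\begin{definition}
A \emph{nerve} in a braided category is a lax braided functor $N$ on $\sB$
such that the maps $1\to N(\mathbf 0)\to N(\mathbf 1)$ and
\begin{equation}\label{eq:segal}
N(\mathbf n)\otimes N(\mathbf 2)\longrightarrow N(\mathbf{n+2})
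\longrightarrow N(\mathbf{n+1})\qquad(n\ge1)
\end{equation}
are isomorphisms. The last arrow multiplies the $n$-th and $(n+1)$-st
factors.
\end{definition}

\begin{theorem}[{Pulmann--\v Severa \cite{PS}}]\label{th:PS}
In any braided monoidal category, $N\mapsto N(\mathbf 2)$ is an equivalence
from nerves, with monoidal natural transformations, to Hopf algebras with
invertible antipode.
\end{theorem}

The product of $N(\mathbf 2)$ comes from the algebra structure of
$\bullet\otimes\bullet$. Its coproduct comes from inserting the unit between
the two factors and inverting \eqref{eq:segal}. In the situation of
\S\ref{ss:YD}, the nerve of $H$ is
\begin{equation}\label{eq:model}
\mathbf n\longmapsto F(A^{\otimes n}),
\end{equation}
where $H$ is identified with $F(A\otimes A)$ by
$h\mapsto S(h_{(1)})\otimes h_{(2)}$.

\begin{theorem}\label{th:twist}
For every $\kappa\in\hZ^\times$ there is an isomorphism of categories
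$\Hopf(q)\to\Hopf(q^\kappa)$, $H\mapsto H^\kappa$, with the following
properties.
\begin{enumerate}[{\rm(i)}]
\item It does not change the underlying graded modules or the underlying
linear maps.
\item It commutes with reduction from $R$ to $\F$.
\item It is independent of the height function. It commutes with regrading
along homomorphisms $\Gamma\to\Gamma'$ which respect the bicharacters,
whenever the regraded Hopf algebra is connected.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{th:twist}}

\subsubsection{Strategy of the proof}
We twist the nerve of $H$ by $g$ and then recover a Hopf algebra by
Theorem~\ref{th:PS}. The twist inserts associators between the two arrows of
\eqref{eq:segal}, so we must show that the composite stays invertible. We
first complete the construction assuming this.

\subsubsection{Construction of $H^\kappa$}
By Lemma~\ref{lem:lax}, $\bullet$ is a commutative algebra in $\hB^g$. It
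determines a strong braided functor $\iota_g\colon\sB\to\hB^g$, which we
take to be the identity on objects. For a lax braided functor
$N\colon\sB\to\cV_q$, Lemmas~\ref{lem:lax} and \ref{lem:B} give a lax
braided functor
\[
N^g=\widehat N\circ\iota_g\colon\ \sB\longrightarrow\cV_q^g=\cV_{q_g}.
\]
It has the same values on objects as $N$. A monoidal natural transformation
$N\to N'$ gives one from $N^g$ to $N'^g$ with the same components.

The composite $\widehat{\iota_g}\circ\iota_{g^{-1}}\colon\sB\to\hB$ is a
strong braided functor which sends the algebra $\bullet$ to itself. It is
therefore canonically isomorphic to the natural functor, and this
isomorphism is the identity on $\mathbf 2$. Hence
\begin{equation}\label{eq:inv}
(N^g)^{g^{-1}}\simeq N
\end{equation}
by an isomorphism which is the identity on $N(\mathbf 2)$.

\begin{lemma}\label{lem:key}
If $N$ is the nerve of a connected Hopf algebra $H$, then $N^g$ is a nerve.
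\end{lemma}

Granting the lemma, $N^g(\mathbf 2)$ is a Hopf algebra in $\cV_{q_g}$ whose
underlying graded module is $H$. This gives a functor
$\Hopf(q)\to\Hopf(q_g)$ satisfying (i). The same construction for $g^{-1}$
is inverse to it by \eqref{eq:inv}. We compose it with the isomorphism
$\Hopf(q_g)\to\Hopf(q^\kappa)$ given by Lemma~\ref{lem:V}.

Reduction and regrading are continuous braided monoidal functors on the
objects concerned, so they commute with each step. The height is used only
to ensure finiteness. This proves (ii) and (iii).

\subsubsection{Proof of Lemma~\ref{lem:key}}
The conditions on $N^g(\mathbf 0)$ and $N^g(\mathbf 1)$ are the same as for
$N$. In each degree, the map \eqref{eq:segal} for $N^g$ is a map between free
modules of the same finite rank. By Nakayama's lemma we may assume that
$R=\F$, and it suffices to prove injectivity.

We use the model \eqref{eq:model}. By Lemma~\ref{lem:lax}, $F$ and $L$ are
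lax braided functors between $\cO(H)^g$ and $\cV_q^g$, and $A$ is a
commutative algebra in $\cO(H)^g$. The functor $N^g$ is the composite of $F$
with the functor $\sB\to\cO(H)^g$ determined by $A$. From now on, modules
over $A$ and tensor products over $A$ are taken in $\cO(H)^g$.

Let $P=A^{\otimes n}$ be a right $A$-module through its last factor, and let
$Q=A\otimes A$ be a left $A$-module through its first factor. Put
$T=P\otimes_AQ\simeq A^{\otimes(n+1)}$. The map \eqref{eq:segal} is the
restriction
\[
s\colon F(P)\otimes F(Q)\longrightarrow T
\]
of the quotient map $P\otimes Q\to T$.

\medskip\noindent
\emph{Step 1. For $W,W'\in\cV_q$, the map
$L(W)\otimes_AL(W')\to L(W\otimes W')$ is an isomorphism.}

We adapt the usual argument for strongly graded rings \cite{Da}. It is
enough to treat the objects $L_\mu=L(\F_\mu)$, where $\F_\mu$ is
one-dimensional of degree $\mu$. The products
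$L_\mu\otimes L_\nu\to L_{\mu+\nu}$ are associative in $\cO(H)^g$, because
$\cV_q^g$ has trivial associator. They are surjective by \eqref{eq:proj} and
the exactness of $L$.

Let $Z$ be the kernel of $L_\mu\otimes_AL_\nu\to L_{\mu+\nu}$. Consider the
morphism
\[
L_\mu\otimes L_{-\mu}\otimes(L_\mu\otimes_AL_\nu)\longrightarrow
L_\mu\otimes_AL_\nu
\]
which multiplies the first two factors and lets the result act on the left.
After suppressing the associators by coherence, it can be written as
\[
a\otimes b\otimes[c\otimes d]\longmapsto[(ab)c\otimes d]=[a\otimes b(cd)],
\]
since $bc$ lies in $L_0=A$. Thus it vanishes on
$L_\mu\otimes L_{-\mu}\otimes Z$. As $L_\mu\otimes L_{-\mu}\to A$ is
surjective, $A$ acts by zero on $Z$. The action is unital, so $Z=0$.

\medskip\noindent
\emph{Step 2. The module $P$ has a descending filtration by $A$-submodules
$P^k$ such that $F(P)_k\subset P^k$ and $\gr^kP\simeq L(F(P)_k)$ as
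$A$-modules. The same holds for $Q$.}

By \eqref{eq:proj}, we have $P\simeq L(Y)$ as an object of $\cO(H)$, where
$Y=A^{\otimes(n-1)}$. Put $P^k=L(Y_{\ge k})$. By adjunction, this is the
largest subobject of $P$ concentrated in heights $\ge k$. The object
$P^k\otimes A$ is concentrated in heights $\ge k$, and the action
$P\otimes A\to P$ is a morphism of $\cO(H)$. Hence $P^k$ is an
$A$-submodule.

The $H$-module $Y_{\ge k}/Y_{\ge k+1}$ is trivial, so $\gr^kP=L(W)$ with
$W=Y_k=F(P)_k$. By \eqref{eq:adj}, a morphism $L(W)\otimes A\to L(W)$ is
determined by its restriction to height $k$, that is, to $W\otimes1$. There
is thus only one unital such morphism, and the induced action is the
standard one. The argument for $Q$ is the same.

\medskip\noindent
\emph{Step 3. The map $s$ is injective.}

Let $T^k$ be the image of $\sum_{i+j\ge k}P^i\otimes Q^j$ in $T$. It is
concentrated in heights $\ge k$, and $T^0=T$. By Steps 1 and 2 we have
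surjections
\begin{equation}\label{eq:gr}
L\bigl((F(P)\otimes F(Q))_k\bigr)\simeq
\bigoplus_{i+j=k}\gr^iP\otimes_A\gr^jQ\longrightarrow T^k/T^{k+1}.
\end{equation}
The characters of the left-hand sides add up to
\[
\ch H\cdot\ch F(P)\cdot\ch F(Q)=(\ch H)^{n+1}=\ch T.
\]
Hence every map \eqref{eq:gr} is bijective. Now $s$ sends
$(F(P)\otimes F(Q))_k$ into $T^k$. Its composite with the projection to
$T^k/T^{k+1}$ is the restriction of \eqref{eq:gr} to height $k$, and so is
injective. This proves Lemma~\ref{lem:key} and Theorem~\ref{th:twist}. \qed

\subsection{Subalgebras and modules}

\begin{lemma}\label{lem:sub}
Let $R=\F$ and $H\in\Hopf(q)$.
\begin{enumerate}[{\rm(i)}]
\item $H$ and $H^\kappa$ have the same graded Hopf subalgebras.
\item Let $W$ be a graded subcoalgebra of $H^\kappa$. If $W$ generates $H$ as
an algebra, then it generates $H^\kappa$.
\item If all primitive elements of $H$ have height one, the same is true of
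$H^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) follows by twisting the inclusion maps in both directions. The
subalgebra of $H^\kappa$ generated by $W$ is a Hopf subalgebra, so (i) gives
(ii).

A nonzero homogeneous primitive element of $H^\kappa$ of height $n$
generates a Hopf subalgebra whose least positive height is $n$. By (i) this
is also a Hopf subalgebra of $H$, and its elements of height $n$ are
primitive in $H$. This gives (iii).
\end{proof}

\begin{theorem}\label{th:mod}
For $H\in\Hopf(q)$ there are an $R$-linear equivalence
$\cO(H)\to\cO(H^\kappa)$, $X\mapsto X^\kappa$, and a natural isomorphism of
graded $R$-modules
\begin{equation}\label{eq:nat}
X^\kappa\otimes H^\kappa\simeq X\otimes H.
\end{equation}
The equivalence preserves characters, and it preserves and reflects exact
sequences. It commutes with the shift of the grading by any
$\delta\in\Gamma$ satisfying $q(\delta,\cdot)=q(\cdot,\delta)=1$.
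\end{theorem}

\begin{proof}
The functor $X\mapsto B=X\otimes H$ is an equivalence from $\cO(H)$ to the
category of Hopf bimodules over $H$ in $\cV_q$ \cite{BD}. Its inverse takes
right coinvariants.

The tensor algebra $T_H(B)=\bigoplus_{n\ge0}B^{\otimes_Hn}$ is a Hopf algebra
graded by $\Gamma\times\Z$. It is the bosonization of the tensor algebra of
$X$ \cite{Be}. We pull $q$ back to $\Gamma\times\Z$. Then $T_H(B)$ is
connected for the height $(\gamma,n)\mapsto\hgt(\gamma)+Cn$ when $C$ is
large. By Theorem~\ref{th:twist}, the Hopf algebra $T_H(B)^\kappa$ is
defined and independent of $C$, and its part with $n=0$ is $H^\kappa$. Its
part with $n=1$ is therefore a Hopf bimodule $B^\kappa$ over $H^\kappa$,
with underlying graded module $B$.

A morphism $B\to B'$ induces a morphism of tensor algebras, which we may
twist. So the same linear map is a morphism $B^\kappa\to B'^\kappa$. The
inverse of the twisting functor gives a construction in the opposite
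direction. The canonical Hopf algebra map
$T_{H^\kappa}(B^\kappa)\to T_H(B)^\kappa$ is the identity for $n\le1$.
Twisting it back, we see that the opposite construction sends $B^\kappa$ to
$B$. The same argument applies in the other order.

Thus $B\mapsto B^\kappa$ is an isomorphism between the two categories of Hopf
bimodules, and it changes neither modules nor maps. Let $X^\kappa$ be the
right coinvariants of $B^\kappa$. This gives the equivalence and
\eqref{eq:nat}. The assertions on characters and exactness follow from
\eqref{eq:nat}. For the last assertion, apply
Theorem~\ref{th:twist}\,(iii) to the automorphism
$(\gamma,n)\mapsto(\gamma+n\delta,n)$ of $\Gamma\times\Z$.
\end{proof}

If $X$ is concentrated in heights $\ge k$, then \eqref{eq:nat} also
identifies $(X^\kappa)_k$ with $X_k$, naturally in $X$.

\subsection{Nichols algebras}\label{ss:Nichols}

Let $V$ be a finite-dimensional graded vector space of height one over a
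field, braided by $q$. Its Nichols algebra $\fB_q$ is the connected Hopf
algebra generated by $V$ whose space of primitive elements is $V$. If $H$ is
any connected Hopf algebra with $H_1=V$, then the subalgebra generated by
$V$ maps onto $\fB_q$; see \cite{AS}. In particular
\begin{equation}\label{eq:Nichols}
H_1=V\ \text{ and }\ \ch H=\ch\fB_q\quad\Longrightarrow\quad H\simeq\fB_q.
\end{equation}

Suppose that $V$ has a homogeneous basis $\theta_i$ of degrees $\alpha_i$. On
a Yetter--Drinfeld module over $\fB_q$, let $E_i$ be the action of
$\theta_i$, and write the coaction as
\[
x\longmapsto1\otimes x+\sum_i\theta_i\otimes\mathsf F_ix+\cdots.
\]
The operators $\mathsf F_i$ define an action of the dual Nichols algebra,
which determines the coaction. The Yetter--Drinfeld condition is equivalent
to the relations
\begin{equation}\label{eq:EF}
\bigl(\mathsf F_iE_j-q(\alpha_j,\alpha_i)E_j\mathsf F_i\bigr)x
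=\delta_{ij}\bigl(1-q(\alpha_i,\gamma)q(\gamma,\alpha_i)\bigr)x
\qquad(x\in X_\gamma).
\end{equation}

\section{Application to quantum groups with divided powers}
\label{sec:Lusztig}

\subsection{Generalized $q$-Schur algebras}

Fix a root datum of finite type, with simple roots $\alpha_i$ $(i\in I)$ and
Weyl group $W$. We follow the notation of \cite{Lu}. For a commutative ring
$\Lambda$ and a unit $z\in\Lambda$, let $\dot U_{\Lambda,z}$ be Lusztig's
modified quantum group over $\Lambda$ at $v=z$. It is generated by the
idempotents $1_\mu$ and the elements $E_i^{(n)}1_\mu$ and $F_i^{(n)}1_\mu$.

For a finite saturated set $\pi$ of dominant weights, let
$S_{\Lambda,z}(\pi)$ be the quotient of $\dot U_{\Lambda,z}$ by the ideal
generated by the $1_\mu$ with $\mu\notin W\pi$. This algebra is free of
finite rank over $\Lambda$ and commutes with base change. It is split
quasi-hereditary, and its standard modules are the Weyl modules; see
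\cite[Chapter 29]{Lu} and \cite{Do}.

\begin{theorem}\label{th:Lusztig}
Let $z,z'\in R^\times$ generate the same closed subgroup of $R^\times$. Then
there are $R$-algebra isomorphisms
\[
S_{R,z}(\pi)\simeq S_{R,z'}(\pi)
\]
which fix every $1_\mu$ and are compatible with the quotient maps as $\pi$
varies.
\end{theorem}

\begin{corollary}\label{cor:field}
Let $\kk$ be $\C$ or a field of positive characteristic, and let
$\zeta,\zeta'\in\kk$ be roots of unity of the same order. The categories of
finite-dimensional unital modules over $\dot U_{\kk,\zeta}$ and
$\dot U_{\kk,\zeta'}$ are isomorphic, by a functor which is the identity on
the underlying weight-graded vector spaces and linear maps. It matches the
simple, Weyl, dual Weyl and indecomposable tilting modules with the same
highest weight.
\end{corollary}

\begin{proof}
In positive characteristic, take for $R$ the finite subfield generated by
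$\zeta$. For $\kk=\C$, choose an isomorphism $\C\simeq\overline\Q_p$ and take
$R=\Z_p[\zeta]$. Extend scalars in Theorem~\ref{th:Lusztig}. Every
finite-dimensional module is a module over some $S_{\kk,\zeta}(\pi)$, which
gives the first assertion. The four classes of modules are defined by the
abelian category and the order on highest weights, so they are preserved.
\end{proof}

\begin{example}
Let $R=\Z_p$ with $p$ odd. Then $S_{R,z}(\pi)$ depends only on the order $e$
of $z$ modulo $p$ and on the $p$-adic valuation of $z^e-1$.
\end{example}

\subsection{Proof of Theorem~\ref{th:Lusztig}}

\subsubsection{Strategy of the proof}
We have $z'=z^\kappa$ for some $\kappa\in\hZ^\times$. Let $\omega$ be the
Teichm\"uller lift of the residue of $z$ to the ring of Witt vectors
$\mathrm W(\F)$. There is a continuous homomorphism
$\mathrm W(\F)[[t]]\to R$ sending $\omega(1+t)$ to $z$. By base change we
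may therefore assume that
\[
R=\mathrm W(\F)[[t]],\qquad z=v=\omega(1+t),\qquad z'=v'=v^\kappa .
\]
Both $v$ and $v'$ are non-constant power series, hence transcendental over
$\Q$. Let $K$ be the fraction field of $R$. A prime on a symbol will
indicate the parameter $v'$.

The algebra $S(\pi)=S_{R,v}(\pi)$ is a product over the cosets of the root
lattice, so we may fix one coset $\lambda_0+\Z[I]$. Let
$\Gamma=\Z[I]\oplus\Z\lambda_0$, where $\lambda_0$ is treated as a free
symbol. Put $\hgt(\alpha_i)=1$, $\hgt(\lambda_0)=0$ and
\[
q(\alpha_i,\alpha_j)=v^{i\cdot j},\qquad
q(\alpha_i,\lambda_0)=q(\lambda_0,\alpha_i)=v_i^{\langle i,\lambda_0\rangle},
\qquad q(\lambda_0,\lambda_0)=1.
\]
Then $q^\kappa$ is given by the same formulas with $v'$ in place of $v$.

We first identify the twist of the positive part of the quantum group. We
then recognize the modules with a Weyl filtration among its
Yetter--Drinfeld modules. These modules determine $S(\pi)$.

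\subsubsection{The positive part}
Let $\ff$ be Lusztig's algebra over $R$, generated by the divided powers
$\theta_i^{(n)}$. Its homogeneous components are free
\cite[Chapter 14]{Lu}. It is an object of $\Hopf(q)$, and $\ff\otimes K$ is
the Nichols algebra $\fB_q$ over $K$ \cite[Chapter 1]{Lu}.

\begin{prop}\label{prop:f}
We have $\ff^\kappa\simeq\ff'$.
\end{prop}

\begin{proof}
Put $H=\ff^\kappa$. Since $\ch H=\ch\ff=\ch\ff'$, \eqref{eq:Nichols}
identifies $H\otimes K$ with $\ff'\otimes K$, fixing the $\theta_i$. We must
show that the lattices $H$ and $\ff'$ are equal.

Let $\ff(i)$ and $H(i)=\ff(i)^\kappa$ be the Hopf subalgebras concentrated in
the degrees $n\alpha_i$ $(n\ge0)$. We have
\[
\Delta(\theta_i^{(n)})=\sum_{a+b=n}v_i^{ab}\,
\theta_i^{(a)}\otimes\theta_i^{(b)}.
\]
Hence all primitive elements of $\ff(i)\otimes\F$ have height one. By
Lemma~\ref{lem:sub}\,(iii), the same holds for $H(i)\otimes\F$. It follows by
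induction on $n$ that the iterated coproduct
$H_{n\alpha_i}\to(H_{\alpha_i})^{\otimes n}$ is injective modulo the maximal
ideal. Both sides have rank one, so it is bijective. Over $K$, this map
sends the divided power $\theta_i^{(n)}\in\ff'$ to a power of $v'$ times
$\theta_i^{\otimes n}$. Therefore $H(i)=\ff'(i)$.

The subspace $\sum_iH(i)\otimes\F$ generates $\ff\otimes\F$. By
Lemma~\ref{lem:sub}\,(ii), it generates $H\otimes\F$. By Nakayama's lemma,
$H$ is generated by the $H(i)=\ff'(i)$, and so $H=\ff'$.
\end{proof}

\subsubsection{Weyl filtrations}
We consider only objects of finite rank supported on $\lambda_0+\Z[I]$. Over
$K$, the substitution
\[
\mathsf F_i=v_i^{-2}(v_i-v_i^{-1})F_i\widetilde K_i
\]
turns \eqref{eq:EF} into the commutation relations of the quantum group.
Thus an object $X$ of $\cO(\ff)$ is a lattice in a finite-dimensional
$\dot U_{K,v}$-module $X_K$, stable under the $E_i^{(n)}$ and under the
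coaction.

Up to units, the components of the coaction are the negative legs of the
quasi-$R$-matrix. They lie in the integral form by \cite[24.1.6]{Lu}. Hence
every $\dot U_{R,v}$-module which is free of finite rank over $R$ is an
object of $\cO(\ff)$. The two notions of morphism agree, since they agree
over $K$.

For an antidominant weight $\lambda$, let $\Delta(\lambda)$ be the Weyl
module with lowest weight $\lambda$. It is the lattice generated under $\ff$
by a lowest weight vector of the corresponding simple module over $K$. The
next lemma is a lattice version of the familiar fact that the modules of a
reductive group are closed under extensions among the modules of a Borel
subgroup \cite{CPSK}.

\begin{lemma}\label{lem:ext}
Let $0\to Y\to X\to\Delta(\lambda)\to0$ be exact in $\cO(\ff)$. If $Y$ is
stable under $\dot U_{R,v}$, then so is $X$.
\end{lemma}

\begin{proof}
Let $x\in X_\lambda$ lift a generator of $\Delta(\lambda)$, and let
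$\bar x$ be its image in the $\dot U_{R,v}$-module $X_K/Y$. Fix $i$ and put
$a=-\langle i,\lambda\rangle\ge0$. Then $E_i^{(k)}\bar x=0$ for $k>a$.

We claim that $F_i^{(n)}\bar x=0$ for all $n>0$. Otherwise, take the largest
$n>0$ with $y=F_i^{(n)}\bar x\ne0$, and put $b=a+2n$. All $F_i^{(k)}$ with
$k>0$ kill $y$, and the weight of $y$ pairs with $i$ to give $-b$. The
commutation formulas \cite[3.1.9]{Lu} give
\[
F_i^{(b)}E_i^{(b)}y=y,\qquad
E_i^{(b)}y\in\sum_{k=0}^nR\,F_i^{(n-k)}E_i^{(b-k)}\bar x=0,
\]
because $b-k>a$. This is a contradiction.

Thus $F_i^{(n)}x\in Y$ for all $i$ and all $n>0$. By the triangular
decomposition, $\dot U_{R,v}\,x\subset\ff x+Y=X$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:Weyl}
We have $\Delta(\lambda)^\kappa\simeq\Delta'(\lambda)$ in $\cO(\ff')$.
\end{lemma}

\begin{proof}
The object $\Delta(\lambda)^\kappa$ has the Weyl character. Over $K$ it is
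therefore the simple module with lowest weight $\lambda$. Hence there is an
injection $\Delta'(\lambda)\to\Delta(\lambda)^\kappa$ which is bijective in
the lowest height. By Theorem~\ref{th:mod}, it is the twist of a morphism
$Y\to\Delta(\lambda)$ which is bijective in the lowest height. The latter is
surjective, because $\Delta(\lambda)$ is generated by its lowest weight
space. So the former is surjective as well.
\end{proof}

\subsubsection{End of the proof}
Let $\cF(\pi)$ be the exact category of $S(\pi)$-modules with a finite Weyl
filtration. By Lemma~\ref{lem:ext}, it consists of all objects of
$\cO(\ff)$ filtered by the $\Delta(\lambda)$ with $\lambda\in W\pi$. By
Theorem~\ref{th:mod}, Proposition~\ref{prop:f} and Lemma~\ref{lem:Weyl}, the
twist is an equivalence of exact categories $\cF(\pi)\to\cF'(\pi)$ which
preserves characters.

We recall some standard facts on split quasi-hereditary algebras
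\cite[\S4]{Ro2}. The category $\cF(\pi)$ contains the finitely generated
projective $S(\pi)$-modules and is closed under kernels of surjections. Its
projective objects are thus exactly these modules. Moreover, a projective
module is determined by its character, because the Weyl multiplicities of the
indecomposable projectives form a unitriangular matrix.

The character of $S(\pi)1_\mu$ does not depend on the parameter. Hence
\[
(S(\pi)1_\mu)^\kappa\simeq S'(\pi)1_\mu\qquad\text{for all }\mu\in W\pi .
\]
Taking the endomorphism ring of the sum over $\mu$, we obtain an isomorphism
$S(\pi)\simeq S'(\pi)$ which fixes every $1_\mu$.

For each $\pi$, the set of such isomorphisms is a non-empty profinite space.
Each of them induces one for every smaller saturated set, since the kernel
of the quotient map is generated by idempotents $1_\mu$. The inverse limit
of these spaces is non-empty by compactness. This gives a compatible family
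and proves Theorem~\ref{th:Lusztig}. \qed

\section{Application to small quantum groups}\label{sec:small}

The argument here is shorter, because a small quantum group is already the
algebra that governs the Yetter--Drinfeld modules. Let $\kk$ be an
algebraically closed field of any characteristic.

\subsection{Small quantum groups of diagonal type}

Let $G$ be a finite abelian group, let $q\colon G\times G\to\kk^\times$ be a
bicharacter, and let $(\alpha_i)_{i\in I}$ be a finite family of elements of
$G$. We denote by $\ell$ the order of the group generated by the values of
$q$. Assume that the Nichols algebra $\fB_q$, on generators $\theta_i$ of
degrees $\alpha_i$, is finite-dimensional.

\begin{definition}
The \emph{small quantum group} $\fu_q$ is the finite-dimensional algebra
whose modules are the $G$-graded Yetter--Drinfeld modules over $\fB_q$.
\end{definition}

It is generated by orthogonal idempotents $1_\gamma$ $(\gamma\in G)$ and the
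elements $E_i,\mathsf F_i$ of \S\ref{ss:Nichols}. We give it the
$\Z$-grading with $\deg E_i=1$, $\deg\mathsf F_i=-1$ and $\deg1_\gamma=0$.

\begin{example}\hfill
\begin{enumerate}[(i)]
\item Let $C$ be a finite abelian group whose order is invertible in $\kk$.
Take $G=C\times\widehat C$ and $q((c,\chi),(c',\chi'))=\chi'(c)$. Then
$\fu_q$ is the Drinfeld double of the bosonization $\fB_q\#\kk C$. Every
finite-dimensional Nichols algebra with a diagonal braiding by roots of
unity occurs in this way, in particular those of super and modular type.
\item Let $\kk=\C$, and let $\zeta$ have odd order $\ell>1$ prime to the
determinant of the symmetrized Cartan matrix of a simple Lie algebra. For
$G=(\Z/\ell)^I$ and $q(\alpha_i,\alpha_j)=\zeta^{i\cdot j}$, we obtain the
usual small quantum group.
\end{enumerate}
\end{example}

\begin{theorem}\label{th:small}
Let $k$ be an integer prime to $\ell$. Then $\fB_{q^k}$ is
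finite-dimensional, and there is an isomorphism of $\Z$-graded
$\kk$-algebras $\fu_q\simeq\fu_{q^k}$ which fixes every $1_\gamma$.
\end{theorem}

\subsection{Proof of Theorem~\ref{th:small}}

Choose $\kappa\in\hZ^\times$ with $\kappa\equiv k\pmod\ell$. Put
$\Gamma=G\times\Z$, with the second coordinate as height, and pull $q$ back
to $\Gamma$. We give $\theta_i$ the degree $(\alpha_i,1)$.

We first choose a ring $R$ with fraction field $K$ and an object
$H\in\Hopf(q)$ such that, over $K$,
\begin{equation}\label{eq:forms}
H\otimes K\simeq\fB_q,\qquad H^\kappa\otimes K\simeq\fB_{q^k}.
\end{equation}

\medskip\noindent
$\bullet$ Case $\operatorname{char}\kk>0$.

Let $R=K$ be the finite field generated by the values of $q$, and let
$H=\fB_q$. By Lemma~\ref{lem:sub}, $H^\kappa$ is generated in height one and
has no primitive elements of greater height. Hence it is $\fB_{q^k}$.

\medskip\noindent
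$\bullet$ Case $\operatorname{char}\kk=0$.

All the data are defined over a cyclotomic field. Embed it in a finite
extension $K$ of some $\Q_p$, with ring of integers $R$. Let $H$ be the
$R$-subalgebra of $\fB_q$ generated by the $\theta_i$. It is an object of
$\Hopf(q)$. Since $q$ and $q^k$ are Galois conjugate over $\Q$, their
Nichols algebras have the same character. Now \eqref{eq:forms} follows from
\eqref{eq:Nichols}.

\medskip
In both cases $\fB_{q^k}$ is finite-dimensional. The objects of finite rank
in $\cO(H)$ are the graded lattices over an $R$-order in $\fu_q$, and
similarly for $H^\kappa$ and $\fu_{q^k}$. Every finite-dimensional graded
module contains such a lattice. After tensoring with $K$,
Theorem~\ref{th:mod} therefore gives an equivalence $\Psi$ between the
categories of finite-dimensional graded modules over $\fu_q$ and
$\fu_{q^k}$. It preserves characters and commutes with the shift of the
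$\Z$-grading.

The module $\Psi(\fu_q1_\gamma)$ is projective. For every graded module $Y$
we have
\[
\dim\Hom\bigl(\Psi(\fu_q1_\gamma),Y\bigr)=\dim1_\gamma Y_0
=\dim\Hom(\fu_{q^k}1_\gamma,Y).
\]
Taking $Y$ simple, we get $\Psi(\fu_q1_\gamma)\simeq\fu_{q^k}1_\gamma$. The
graded endomorphism ring of the sum over $\gamma$ now gives the required
isomorphism over $K$.

In positive characteristic we extend scalars to $\kk$. In characteristic
zero, such isomorphisms form a scheme of finite type over $\overline\Q$
with a $\overline K$-point. By the Nullstellensatz it has a
$\overline\Q$-point, and hence a $\kk$-point. \qed

\begin{corollary}\label{cor:form}
Let $\kk=\overline\F_p$. Then every algebra $\fu_q$, and every algebra
$S_{\kk,\zeta}(\pi)$ with $\zeta\in\kk^\times$, is obtained by extension of
scalars from an $\F_p$-algebra.
\end{corollary}

\begin{proof}
The Frobenius twists of these algebras are $\fu_{q^p}$ and
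$S_{\kk,\zeta^p}(\pi)$. They are isomorphic to the original algebras by
Theorems~\ref{th:small} and \ref{th:Lusztig}. A finite-dimensional
$\overline\F_p$-algebra which is isomorphic to its Frobenius twist has an
$\F_p$-form \cite[Lemma 2.1]{Ke}.
\end{proof}

\begin{remark}
The twist really changes the positive part. In type $A_2$, for a root of
unity $\zeta$ of large order, the only relation of degree
$2\alpha_1+\alpha_2$ is
\[
\theta_1^2\theta_2-(\zeta+\zeta^{-1})\theta_1\theta_2\theta_1
+\theta_2\theta_1^2=0 .
\]
Thus the positive part, graded by the root lattice, determines
$\zeta+\zeta^{-1}$. The isomorphisms above therefore cannot, in general,
send each $E_i$ to a scalar multiple of itself.
\end{remark}

\begin{remark}
Theorem~\ref{th:mod} does not require finite type. Over a finite field,
Lemma~\ref{lem:sub} shows that $\fB_q^\kappa\simeq\fB_{q^\kappa}$ for every
Nichols algebra of diagonal type, finite-dimensional or not. Hence
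$\cO(\fB_q)$ and $\cO(\fB_{q^\kappa})$ are equivalent, and their simple
objects have the same characters. Likewise, the proof of
Proposition~\ref{prop:f} applies to any Cartan datum. We have not treated
the divided power algebras of super type of Angiono and Vay \cite{AV}.
\end{remark}

\end{document}
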